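\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
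\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}

\title[The Weyl Law for Resonances]{On the Weyl Law for the Resonances of Spherical and Non-Spherical Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the resonances of $-\Delta+V$ in $\R^n$, $n\ge2$, for bounded potentials of compact support. For every nonzero radial potential, with no condition on smoothness or sign, the counting function is shown to be $c_na^nr^n+o(r^n)$, where $a$ is the radius of the support. The same law is proved for non-radial potentials which are supported in a ball and have a real, nowhere vanishing leading term at its boundary. In odd dimensions we also obtain the conjectured lower bound $cr^n$ for every nonzero even potential of one sign.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:int}

Our point of departure is the family of perturbed Bessel operators
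\be\label{eq:tau}
\tau_l=-\frac{d^2}{dx^2}+\frac{\nu^2-\frac14}{x^2}+q(x),\qquad \nu=l+\frac{n-2}{2},\quad l\in\N_0,\quad x>0,
\ee
into which the Schr\"odinger operator $-\Delta+V$ in $\R^n$, $n\ge2$, decomposes if the potential is radial, $V(x\xi)=q(x)$. Here and below, points of $\R^n$ are written as $x\xi$ with $x\ge0$ and $\xi$ in the unit sphere $\Sp$. Whether $V$ is radial or not, we always suppose that
\be\label{eq:V}
V\in L^\infty(\R^n),\qquad V(x\xi)=0\quad\text{for } x>a.
\ee
Complex values are permitted.

For real $q$, the spectral theory of a single $\tau_l$ is encoded in its singular Weyl--Titchmarsh function $M_l$. Kostenko and Teschl \cite{kt} constructed entire solutions $\phi$ and $\theta$, the first one regular at $x=0$, for which $M_l$ is a generalized Nevanlinna function (see also \cite{gz}, \cite{kst}, \cite{kt2}). Under assumption \eqref{eq:V} one has
\[
M_l(k^2)=-\frac{W(f_l(k),\theta(k^2))}{W(f_l(k),\phi(k^2))},
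\]
where $f_l(k,x)$ is the solution which equals $\sqrt{x}H^{(1)}_\nu(kx)$ for $x\ge a$. Hence $M_l$ continues through the continuous spectrum, and the poles of the continuation are the resonances with angular momentum $l$.

For general $V$, the resonances are the poles of the continued resolvent $(-\Delta+V-k^2)^{-1}$. It is meromorphic on $\C$ if $n$ is odd and on the Riemann surface of the logarithm if $n$ is even. To treat both cases together, we put $s=1$ for odd $n$ and fix a sheet number $s\in\Z\setminus\{0\}$ for even $n$. Let $\cR$ be the set of all $k$ in the upper half plane $\C_+$ for which $\E^{\I\pi s}k$ is a resonance, repeated according to multiplicity, and let
\be\label{eq:N}
N(r)=\#\{k\in\cR:\ 1\le|k|\le r\}.
\ee
For odd $n$ this is the usual counting function up to a bounded term.

On the real line, the counting function is known to have linear asymptotics for every potential, and the coefficient depends only on the length of the convex hull of the support \cite{zw87}. In higher dimensions one has $N(r)=O(r^n)$ by \cite{zw89a} and \cite{vo}, and two problems have been studied for a long time:
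\begin{itemize}
\item the lower bound $N(r)\ge cr^n$ for large $r$, which is conjectured for odd $n$ and all real $V\ne0$ (see \cite{zw17} and also \cite{fr}).
\item the existence of an asymptotic formula for $N(r)$.
\end{itemize}
Let us recall what is known for odd $n$. For smooth real $V\neq0$, S\'a Barreto \cite{sb} proved $\limsup N(r)/r>0$. For potentials of one sign, Lax and Phillips \cite{lp} and Vasy \cite{va} found $cr^{n-1}$ resonances on the imaginary axis. The order of growth of $N$ equals $n$ for generic potentials \cite{ch05}, \cite{chh05}, whereas there are complex potentials without any resonances \cite{ch06}. (For even $n$ the order is $n$ generically \cite{chh10} and also for potentials of one sign \cite{ch15}.)

As to the second problem, Zworski \cite{zw89b} proved for odd $n$ the Weyl law
\be\label{eq:weyl}
N(r)=c_na^nr^n+o(r^n),\qquad r\to\infty,
\ee
under two assumptions: $V$ is radial, and it jumps at the boundary, that is, $q\in C^2[0,a]$ and $q(a)\ne0$. Stefanov \cite{st} computed $c_n$ (see \eqref{eq:cn} below) and showed that \eqref{eq:weyl} is, in integrated form, an upper bound for all potentials. Christiansen \cite{ch12}, Dinh and Vu \cite{dv}, and Dinh and Nguy\^en \cite{dn} obtained asymptotic results for generic members of holomorphic families which contain one of Zworski's potentials. Sj\"ostrand \cite{sj} proved a Weyl law near the real axis for randomly perturbed potentials. These results do not decide whether a given potential satisfies \eqref{eq:weyl}. As far as we know, \eqref{eq:weyl} has not been established for any $V\in C_c^\infty(\R^n)$, and even the lower bound has remained open within the radial class.

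The purpose of this paper is to show that each of Zworski's two assumptions is sufficient by itself. We prove in Theorem~\ref{th:main} that \eqref{eq:weyl} holds in all dimensions $n\ge2$ if either
\begin{itemize}
\item $V$ is radial and $a$ is the radius of its support, or
\item $V(x\xi)=(a-x)^\alpha(h(\xi)+o(1))$ as $x\uparrow a$, where $\alpha\ge0$ and $h$ is real, continuous, and nowhere zero.
\end{itemize}
The first case is the full analogue of the one-dimensional theorem, and it settles both problems for radial potentials. In the second case there is no symmetry, and $V$ is arbitrary away from the boundary. In addition, Theorem~\ref{th:low} gives the lower bound $N(r)\ge cr^n$ in odd dimensions for every nonzero even potential of one sign, whatever the shape of its support. The conjecture for general real potentials is not proved here.

The proof of \eqref{eq:weyl} rests on two ideas:
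\begin{enumerate}
\item a transfer of lower bounds from zero energy to all energies, and
\item an averaging argument on the sphere.
\end{enumerate}
In the radial case one has to show that the Weyl functions of $\tau_l$ and of the free operator, both taken on $(0,a)$ at the endpoint $a$, are not exponentially close when $l$ and $k$ tend to infinity together. For a general $q$ no asymptotic expansion of their difference is available. At $k=0$, however, the angular momentum can serve as a spectral parameter, as in fixed energy inverse scattering \cite{dni}, \cite{ho}. The local Borg--Marchenko theorem \cite{si} then gives the required bound for a set of $l$ of density one, and the maximum principle extends it to all $k$ of the order of $l$. In the non-radial case the angular momenta are coupled. The coupling matters only for those $l$ at which the scattering matrix passes from being exponentially large to being close to one, and there we remove it by a similarity transformation. In both cases the zeros are finally counted through limits of subharmonic functions, in the spirit of \cite{ch12} and \cite{dn}.

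The paper is arranged as follows. Section~\ref{sec:ex} treats the free operator and introduces $c_n$. Section~\ref{sec:as} contains the asymptotic analysis of the perturbed problem, and Section~\ref{sec:res} the two theorems. The auxiliary results on subharmonic functions, on bounded analytic functions, and on averaging are proved in Appendices~\ref{app:sub}, \ref{app:bdd}, and \ref{app:av}.

\section{An example}
\label{sec:ex}

We first look at the case $V=0$. Replacing $V$ by $a^2V(a\,\cdot)$ multiplies the resonances by $a$, and so we take $a=1$ in all proofs. Let $\B$ be the unit ball and let $\Pi_l$ be the projection in $L^2(\Sp)$ onto the spherical harmonics of degree $l$. Its rank is
\be\label{eq:dl}
d_l=\frac{2\,l^{n-2}}{(n-2)!}(1+o(1)),\qquad l\to\infty.
\ee
We write $\diag(b_l)=\sum_l b_l\Pi_l$. By a \emph{sector} we mean a set $\{\delta\le\arg k\le\pi-\delta\}$ with $\delta>0$. The letters $c$, $C$ stand for positive constants, and $\|\cdot\|_1$ is the trace norm.

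Let $R_0(k)$ be the free resolvent compressed to $L^2(\B)$. It is the direct sum of the operators $R_{0,l}(k)$ in $L^2(0,1)$ with kernels
\be\label{eq:green}
\frac{\I\pi}{2}\sqrt{xy}\,J_\nu(k\min(x,y))\,H^{(1)}_\nu(k\max(x,y)),
\ee
and it satisfies the standard estimate (see \cite{ag})
\be\label{eq:agmon}
\|R_0(k)\|\le C|k|^{-1},\qquad 0\le\arg k\le\pi,\quad |k|\ge1.
\ee
Define $\cJ(k):L^2(\Sp)\to L^2(\B)$ by
\[
(\cJ(k)Y)(x\xi)=x^{1-n/2}J_\nu(kx)Y(\xi),\qquad Y\in\ran\Pi_l,
\]
and denote transposition with respect to the bilinear $L^2$ pairings by $\top$. The continuation formulas \cite[\S10.11]{dlmf} give
\be\label{eq:mono}
R_0(\E^{\I\pi s}k)=R_0(k)-\I\pi s\,\cJ(k)\cJ(k)^\top.
\ee
Note that $\cJ(k)^*\cJ(k)=\diag(j_l(k))$, where $j_l(k)=\int_0^1x|J_\nu(kx)|^2dx$. From $|J_\nu(k)|\le|k/2|^\nu\E^{|\im k|}/\Gamma(\nu+1)$ we obtain
\be\label{eq:jl}
j_l(k)\le\E^{3|k|}\quad\text{for all } l,\qquad j_l(k)\le\E^{-l}\quad\text{for } l\ge11|k|.
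\ee
For real $k$ with $|k|\ge1$ we have
\be\label{eq:jlreal}
\sup_l j_l(k)\le C|k|^{-1},\qquad \sum_l d_l\,j_l(k)\le C|k|^{n-2}.
\ee
The first bound follows from \eqref{eq:agmon} and \eqref{eq:mono} with $s=1$, the second from the addition theorem for Bessel functions.

Next, for $\nu\ge0$ and $k\in\C_+$ put
\be\label{eq:Psi}
\omega=\omega(\nu,k)=\sqrt{\nu^2-k^2},\qquad \Psi(\nu,k)=\omega+\nu\log k-\nu\log(\nu+\omega),
\ee
with principal branches. In a sector, both $\re\omega$ and $|\omega|$ are comparable with $\nu+|k|$. As $k\to\infty$ in a sector,
\be\label{eq:debye}
J_\nu(k)=\frac{\E^{\Psi(\nu,k)}}{\sqrt{2\pi\omega}}(1+o(1))\qquad\text{uniformly in }\nu\ge0.
\ee
Indeed, this is Hankel's formula if $\nu$ stays bounded and Debye's formula if $\nu\to\infty$ (see \cite[\S\S10.40, 10.41]{dlmf}, applied to $I_\nu(-\I k)$). The function $\Psi$ is homogeneous of degree one, and
\be\label{eq:dPsi}
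\partial_k\Psi=\frac{\omega}{k},\qquad \E^{\partial_\nu\Psi}=\frac{k}{\nu+\omega},\qquad
\Big|\frac{k}{\nu+\omega}\Big|^2=\Big|\frac{\nu-\omega}{\nu+\omega}\Big|<1\quad(\nu>0).
\ee
Thus, for $z\in\C_+$, the function $t\mapsto\re\Psi(t,z)$ decreases strictly from $\im z$ to $-\infty$ on $[0,\infty)$. We set
\be\label{eq:U}
U(z)=\frac{4}{(n-2)!}\int_0^\infty\big(\re\Psi(t,z)\big)_+\,t^{n-2}dt,\qquad z\in\C_+,
\ee
and $U(z)=0$ for $\im z\le0$. This function is homogeneous of degree $n$. The constant in \eqref{eq:weyl} is
\be\label{eq:cn}
c_n=\frac{n}{2\pi}\int_0^\pi U(\E^{\I\vartheta})\,d\vartheta>0.
\ee

Finally, let $R_l^D(\lam)$ be the resolvent of the Friedrichs realization of the free expression \eqref{eq:tau} on $(0,1)$. Its spectrum lies in $[\nu^2,\infty)$. The regular solution normalized at $x=1$ is
\[
p_l(\lam,x)=\frac{\sqrt{x}J_\nu(kx)}{J_\nu(k)}=x^{\nu+1/2}+\lam R_l^D(\lam)x^{\nu+1/2},\qquad\lam=k^2,
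\]
and hence
\be\label{eq:p}
\|p_l(\lam)\|_{L^2(0,1)}\le1+\frac{|\lam|}{\dist(\lam,[\nu^2,\infty))}.
\ee
For large nonreal $k$ it is concentrated near $x=1$.

\begin{lemma}\label{lem:layer}
Fix $\alpha\ge0$, $\delta\in(0,1)$, and $d\in\N$, and put
\be\label{eq:w}
w_l=w_l(k)=\Gamma(\alpha+1)^{1/2}(2\omega)^{-(\alpha+1)/2}.
\ee
As $k\to\infty$ in a sector, the functions $p_l=p_l(k^2,\cdot)$ satisfy, uniformly in $l$,
\begin{gather}
\int_0^1(1-x)^\alpha|p_l|^2dx=O(|w_l|^2),\qquad \int_0^{1-\delta}|p_l|^2dx=o(|w_l|^2),\label{eq:layer1}\\
\int_0^1(1-x)^\alpha p_l\,p_{l'}\,dx=w_lw_{l'}(1+o(1)),\qquad |l-l'|\le d.\label{eq:layer2}
\end{gather}
\end{lemma}

\begin{proof}
For $x\in[\frac12,1]$, formulas \eqref{eq:debye} and \eqref{eq:dPsi} give
\[
p_l(k^2,x)=(1+o(1))\Big(\frac{x\,\omega(\nu,k)}{\omega(\nu,kx)}\Big)^{1/2}\exp\Big(-\int_x^1\omega(\nu,ky)\frac{dy}{y}\Big).
\]
Therefore $|p_l(k^2,x)|\le C\E^{-c|\omega|(1-x)}$ on $[\frac12,1]$, and
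\[
p_l(k^2,1-y/|\omega|)=\E^{-y\omega/|\omega|}+o(1)
\]
locally uniformly in $y\ge0$. For $x\le\frac12$ we have $p_l(k^2,x)=p_l(k^2,\frac12)\,p_l(k^2/4,2x)$, so that $\int_0^{1/2}|p_l|^2dx\le C\E^{-c|\omega|}$ by \eqref{eq:p}. This proves \eqref{eq:layer1}. The values of $\omega$ for $l$ and $l'$ have ratio $1+o(1)$. Hence \eqref{eq:layer2} follows from the substitution $x=1-y/|\omega|$ and dominated convergence.
\end{proof}

\section{Asymptotics of the scattering matrix}
\label{sec:as}

\subsection{General results}

Let $V$ satisfy \eqref{eq:V} with $a=1$. By \eqref{eq:agmon} there is $k_0\ge1$ such that $\|V\|_\infty\|R_0(k)\|\le\frac12$ on
\[
\Omega=\{k:\ 0\le\arg k\le\pi,\ |k|\ge k_0\}.
\]
The operators
\be\label{eq:S}
T(k)=(I+VR_0(k))^{-1}V,\qquad S(k)=I-\I\pi s\,\cJ(k)^\top T(k)\cJ(k)
\ee
are analytic in a neighborhood of $\Omega$. For $s=1$, the second one is similar to the scattering matrix. The polar decomposition of $\cJ(k)$ shows that
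\be\label{eq:SX}
S(k)=I+\diag(j_l^{1/2})\,X(k)\,\diag(j_l^{1/2}),\qquad\|X(k)\|\le C,\quad k\in\Omega.
\ee
This identity provides all the upper bounds we need. For lower bounds we use one of the following assumptions.

\begin{hypothesis}\label{hyp:rad}
The potential satisfies \eqref{eq:V}, it is radial, $V(x\xi)=q(x)$, and $a$ belongs to the essential support of $q$.
\end{hypothesis}

\begin{hypothesis}\label{hyp:bd}
The potential satisfies \eqref{eq:V}, and there are $\alpha\ge0$ and a continuous function $h:\Sp\to\R\setminus\{0\}$ such that
\[
V(x\xi)=(a-x)^\alpha\big(h(\xi)+o(1)\big),\qquad x\uparrow a,
\]
uniformly in $\xi$.
\end{hypothesis}

\subsection{Weyl functions for large angular momenta}

Assume Hypothesis~\ref{hyp:rad}. Then $S(k)=\diag(S_l(k))$, and for $k\in\Omega\cap\C_+$
\be\label{eq:Sl}
S_l(k)=1-\I\pi s\,J_\nu(k)^2A_l(k),\qquad A_l(k)=\int_0^1q\,p_l\,(I+R_{0,l}(k)q)^{-1}p_l\,dx.
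\ee
We compare $A_l$ with
\be\label{eq:Bl}
B_l(\lam)=\int_0^1q\,p_l\,(I+R^D_l(\lam)q)^{-1}p_l\,dx,
\ee
which is analytic where $\dist(\lam,[\nu^2,\infty))>\|q\|_\infty$. If $\phi$ is the regular solution of $\tau_l\phi=\lam\phi$, then $(I+R_l^D(\lam)q)^{-1}p_l=\phi(\lam,\cdot)/\phi(\lam,1)$. So, by the Lagrange identity, $B_l$ is the difference of the two Weyl functions at the endpoint $x=1$:
\be\label{eq:Bm}
B_l(\lam)=\frac{\phi'(\lam,1)}{\phi(\lam,1)}-p_l'(\lam,1).
\ee

\begin{lemma}\label{lem:zero}
Assume Hypothesis~\ref{hyp:rad}. There is a set $\cL\subset\N$ of density one such that $\log|B_l(0)|=o(l)$ as $l\to\infty$ in $\cL$.
\end{lemma}

\begin{proof}
The substitution $x=\E^{-t}$, $\phi(0,x)=\sqrt{x}\,y(t)$ turns $\tau_l\phi=0$ into
\be\label{eq:half}
-y''+Qy=-\nu^2y,\qquad Q(t)=\E^{-2t}q(\E^{-t})\in L^1(0,\infty).
\ee
The regular solution becomes the Jost solution $y(\nu,t)\sim\E^{-\nu t}$, $t\to\infty$. The latter is analytic in $\re\nu>0$ and satisfies $\E^{\nu t}y(\nu,t)=1+O(|\nu|^{-1})$ uniformly in $t\ge0$. Hence, for $\nu_0$ large, the function
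\[
F(\nu)=-\frac{y'(\nu,0)}{y(\nu,0)}-\nu=\frac{1}{y(\nu,0)}\int_0^\infty\E^{-\nu t}Q(t)y(\nu,t)\,dt
\]
is analytic and bounded for $\re\nu>\nu_0$. By \eqref{eq:Bm} we have $B_l(0)=F(l+\frac{n-2}{2})$ for large $l$. In view of Lemma~\ref{lem:dens}, it suffices to exclude an estimate
\be\label{eq:small}
|F(\nu)|\le C\E^{-2\eps\re\nu},\qquad\re\nu>\nu_0,
\ee
with $\eps>0$.

This is an instance of the local Borg--Marchenko theorem \cite{si}. Since $Q$ may be complex, we include the short argument, which follows Bennewitz \cite{be}. Let $y_1$, $y_2$ be the solutions of \eqref{eq:half} with initial data $(1,-\nu)$ and $(0,1)$ at $t=0$. They are entire in $\nu$, and for fixed $t$
\[
y_1(\nu,t)=\E^{-\nu t}+O\big(|\nu|^{-1}\E^{|\re\nu|t}\big),\qquad y_2(\nu,t)=O\big(|\nu|^{-1}\E^{|\re\nu|t}\big).
\]
In particular, $\E^{\nu t}y_1(\nu,t)\to1$ as $\nu\to\infty$ in $\re\nu\le\nu_0$. If \eqref{eq:small} holds and $t\le\eps$, the same is true in $\re\nu>\nu_0$, because there
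\[
y_1(\nu,t)=\frac{y(\nu,t)}{y(\nu,0)}+F(\nu)y_2(\nu,t).
\]
By Liouville's theorem $y_1(\nu,t)=\E^{-\nu t}$ for $t\le\eps$. Thus $Q=0$ a.e.\ on $(0,\eps)$, contrary to Hypothesis~\ref{hyp:rad}.
\end{proof}

The next lemma is the central point of the radial case.

\begin{lemma}\label{lem:all}
Assume Hypothesis~\ref{hyp:rad}. Then $l^{-1}\log|A_l(lz)|\to0$ in $L^1_\loc(\C_+)$ as $l\to\infty$ in $\cL$.
\end{lemma}

\begin{proof}
Let $O$ be a domain with $0\in O$ whose closure is a compact subset of $\C\setminus[1,\infty)$. For $\lam\in l^2O$ we have $\|R_l^D(\lam)\|\le Cl^{-2}$, and $\|p_l(\lam)\|\le C$ by \eqref{eq:p}. So for large $l$ the functions
\[
v_l(\zeta)=l^{-1}\log|B_l(l^2\zeta)|
\]
are subharmonic in $O$ and satisfy $v_l\le C/l$. By Lemma~\ref{lem:zero}, $v_l(0)\to0$ along $\cL$. Hence this family is relatively compact in $L^1_\loc(O)$, and by \eqref{eq:hartogs} every limit $v$ satisfies $v\le0$ and $v(0)=0$. The maximum principle gives $v=0$. As $O$ was arbitrary and $z\mapsto z^2$ maps $\C_+$ conformally onto $\C\setminus[0,\infty)$, we conclude that $l^{-1}\log|B_l(l^2z^2)|\to0$ in $L^1_\loc(\C_+)$.

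Now let $k=lz$ with $z$ in a compact subset of $\C_+$. The operator $R_{0,l}(k)-R_l^D(k^2)$ has kernel $g\,p_l(x)p_l(y)$ with some $g=g_l(k)\in\C$. Its norm is $|g|\|p_l\|^2$, and this is $O(l^{-1})$ by \eqref{eq:agmon}. Since $|A_l|\le C\|p_l\|^2$, we get $gA_l=O(l^{-1})$. The function $f=(I+R_{0,l}q)^{-1}p_l$ satisfies $(I+R_l^Dq)f=(1-gA_l)p_l$. Consequently
\[
A_l(k)=(1-gA_l(k))B_l(k^2)=(1+O(l^{-1}))B_l(k^2),
\]
and the lemma follows.
\end{proof}

\subsection{Non-radial potentials}

Under Hypothesis~\ref{hyp:bd} the operator $S(k)$ is no longer diagonal, but its leading part is explicit. We use the letter $h$ also for the operator of multiplication by $h$ in $L^2(\Sp)$.

\begin{lemma}\label{lem:H}
Assume Hypothesis~\ref{hyp:bd}. For $k\in\Omega\cap\C_+$ put
\be\label{eq:e}
E(k)=\diag(e_l(k)),\qquad e_l(k)=-\I\pi s\,J_\nu(k)^2w_l(k)^2.
\ee
Then, for large $k$ in a sector,
\be\label{eq:EH}
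\det S(k)=\det\big(I+E(k)H(k)\big),
\ee
where the operators $H(k)$ satisfy $\|H(k)-h\|\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Write $V=\varrho V_1\varrho$ with $\varrho=(1-x)^{\alpha/2}$ and $V_1\in L^\infty(\B)$. Since $T=V-V(I+R_0V)^{-1}R_0V$, we have $T(k)=\varrho T_1(k)\varrho$, where $\|T_1(k)-V_1\|=O(|k|^{-1})$. Define $Z:L^2(\Sp)\to L^2(\B)$ by
\[
(ZY)(x\xi)=w_l^{-1}(1-x)^{\alpha/2}x^{(1-n)/2}p_l(k^2,x)Y(\xi),\qquad Y\in\ran\Pi_l.
\]
Then $\|Z\|\le C$ by \eqref{eq:layer1}, and $\varrho\cJ=Z\diag(J_\nu(k)w_l)$. So \eqref{eq:EH} holds with $H=Z^\top T_1Z$.

The function $V_1(x\xi)-h(\xi)$ is bounded and tends to zero as $x\uparrow1$. By the second estimate in \eqref{eq:layer1}, this implies $\|H-Z^\top hZ\|\to0$. Furthermore,
\[
\Pi_{l'}Z^\top hZ\,\Pi_l=\Big(\frac{1}{w_lw_{l'}}\int_0^1(1-x)^\alpha p_l\,p_{l'}\,dx\Big)\Pi_{l'}h\Pi_l.
\]
If $h$ is replaced by a polynomial of degree $d$, only the blocks with $|l-l'|\le d$ are nonzero, and \eqref{eq:layer2} gives $\|Z^\top hZ-h\|\to0$. Since $\|Z\|\le C$, this extends to continuous $h$ by uniform approximation.
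\end{proof}

\section{Resonances}
\label{sec:res}

\subsection{Some general facts}

A point $k\neq0$ is a resonance if and only if $I+VR_0(k)$ is not invertible in $L^2(\B)$. Its multiplicity is the Gohberg--Sigal multiplicity of $k$ as a characteristic value of this family. This multiplicity is additive for products, and for trace class perturbations of the identity it is the order of the zero of the determinant (see \cite[Chapter~3 and Appendix~C]{dz}). By \eqref{eq:mono},
\[
I+VR_0(\E^{\I\pi s}k)=(I+VR_0(k))\big(I-\I\pi s\,T(k)\cJ(k)\cJ(k)^\top\big),\qquad k\in\Omega.
\]
Hence the points of $\cR\cap\Omega$ are, with multiplicities, the zeros of
\[
D(k)=\det S(k)
\]
in $\Omega\cap\C_+$. We put
\[
u_r(z)=r^{-n}\log|D(rz)|\quad\text{for } z\in\C_+,\qquad u_r(z)=0\quad\text{for }\im z\le0.
\]
On each compact subset of $\C\setminus\{0\}$ this is defined for large $r$. The following estimates are known, the last one being a form of Stefanov's bound \cite{st}. They are quickly derived from \eqref{eq:SX}.

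\begin{lemma}\label{lem:D}
Let $V$ satisfy \eqref{eq:V} with $a=1$. Then:
\begin{enumerate}
\item $\log|D(k)|\le C|k|^n$ for $k\in\Omega$.
\item For large real $k$, the function $D$ has a continuous logarithm which is $O(|k|^{n-2})$.
\item $u_r\le U+o(1)$ as $r\to\infty$, locally uniformly in $\C_+$.
\end{enumerate}
The first two statements also hold for the determinant of the restriction of $S(k)$ to any sum of spaces $\ran\Pi_l$ which reduces all $S(k)$.
\end{lemma}

\begin{proof}
By \eqref{eq:SX} and Weyl's inequality,
\[
|D(k)|=|\det(I+\diag(j_l)X(k))|\le\prod_l(1+Cj_l(k))^{d_l}.
\]
Together with \eqref{eq:dl} and \eqref{eq:jl} this gives (1). In a sector we have $j_l(k)=|J_\nu(k)|^2\|p_l\|^2\le C\E^{2\re\Psi(\nu,k)}$ by \eqref{eq:debye} and \eqref{eq:p}. Using this for $l\le11|k|$ and \eqref{eq:jl} otherwise, we bound $u_r(z)$ by a Riemann sum for \eqref{eq:U} plus $o(1)$, which is (3). For large real $k$, \eqref{eq:jlreal} shows that $\|S(k)-I\|\le\frac12$ and $\|S(k)-I\|_1\le C|k|^{n-2}$. So $\tr\log S(k)$ is the logarithm required in (2). The same arguments apply to restrictions.
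\end{proof}

In particular, Lemma~\ref{lem:glue} applies on every annulus to $g_j(z)=D(r_jz)$ and $N_j=r_j^n$, whenever $r_j\to\infty$.

\subsection{Main Theorem}

We can now state and prove the Weyl law, together with the limiting distribution of the resonances.

\begin{theorem}\label{th:main}
Let $n\ge2$, and assume either Hypothesis~\ref{hyp:rad} or Hypothesis~\ref{hyp:bd}. Then the counting function \eqref{eq:N} satisfies
\[
N(r)=c_na^nr^n+o(r^n),\qquad r\to\infty,
\]
with $c_n$ given by \eqref{eq:cn}. Moreover, with $U$ as in \eqref{eq:U},
\be\label{eq:vague}
\frac{1}{r^n}\sum_{k\in\cR}\delta_{k/r}\to\frac{a^n}{2\pi}\Delta U\qquad\text{vaguely on }\C\setminus\{0\}.
\ee
\end{theorem}

We first reduce the theorem to a statement about $u_r$ and then verify this statement under each of the two hypotheses. Recall that we may take $a=1$.

\subsubsection{Step 1. Reduction to the upper half plane}

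It suffices to show that
\be\label{eq:goal}
u_r\to U\quad\text{in } L^1_\loc(\C_+).
\ee
Indeed, by Lemma~\ref{lem:glue} every sequence $r_j\to\infty$ has a subsequence along which $u_{r_j}$ converges in $L^1_\loc(\C\setminus\{0\})$. The limit vanishes in the lower half plane, so it equals $U$ if \eqref{eq:goal} holds. The same lemma then gives \eqref{eq:vague}.

The mean of $U$ over the circle $|z|=\rho$ is $c_n\rho^n/n$. Therefore the measure $\frac{1}{2\pi}\Delta U$ does not charge such circles, and it gives the mass $c_n(1-2^{-n})$ to the annulus $\frac12<|z|\le1$. Hence
\[
N(r)-N(r/2)=c_n(1-2^{-n})r^n+o(r^n),
\]
and summation over $r,r/2,r/4,\dots$ yields the asymptotics of $N(r)$.

\subsubsection{Step 2. The radial case}

\begin{proof}[Proof of Theorem~\ref{th:main} under Hypothesis~\ref{hyp:rad}]
Here $D=\prod_lS_l^{d_l}$, and $|S_l-1|\le Cj_l$ by \eqref{eq:SX}. Thus, uniformly in $l$, we have $\log|S_l(k)|\le C|k|$ in $\Omega$ and $S_l(k)=1+O(|k|^{-1})$ on the real axis. So Lemma~\ref{lem:glue} applies to $g_j(z)=S_{l_j}(r_jz)$ and $N_j=r_j$, for arbitrary $l_j$ and $r_j\to\infty$. It shows that the functions
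\[
\sigma_{l,r}(z)=r^{-1}\log|S_l(rz)|
\]
are relatively compact in $L^1_\loc(\C_+)$ along every such sequence. In particular, their $L^1$ norms over a compact set are bounded for large $r$, uniformly in $l$.

Let $l\to\infty$ in $\cL$. By \eqref{eq:Sl}, \eqref{eq:debye}, and Lemma~\ref{lem:all},
\[
l^{-1}\log|S_l(lz)-1|\to2\re\Psi(1,z)
\]
locally in measure in $\C_+$. The limit is a nonconstant harmonic function and hence nonzero a.e. It follows that $\sigma_{l,l}\to2(\re\Psi(1,\cdot))_+$ locally in measure and then, by compactness, in $L^1_\loc(\C_+)$.

Now fix a compact set $K\subset\C_+$. Choose $t_1\ge11\max_K|z|$ such that $\re\Psi(t_1,z)<0$ on $K$. By \eqref{eq:jl},
\[
u_r(z)=\frac1r\sum_{l\le t_1r}\frac{d_l}{r^{n-2}}\,\sigma_{l,r}(z)+o(1)
\]
uniformly on $K$. The errors
\[
\big\|\sigma_{l,r}-2(\re\Psi(l/r,\cdot))_+\big\|_{L^1(K)}
\]
are uniformly bounded. For each $\delta>0$ they tend to zero uniformly in $l\in\cL\cap[\delta r,t_1r]$, because $\sigma_{l,r}(z)=\frac lr\sigma_{l,l}(\frac rlz)$ and $\Psi$ is homogeneous. The number of the remaining $l\le t_1r$ is at most $\delta r+o(r)$. Since $\delta$ is arbitrary, we may replace every $\sigma_{l,r}$ by $2(\re\Psi(l/r,\cdot))_+$ at the cost of $o(1)$ in $L^1(K)$. By \eqref{eq:dl}, the resulting sum converges to $U$. This proves \eqref{eq:goal}.
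\end{proof}

\subsubsection{Step 3. The non-radial case}

Here we bound $D$ from below at one well-chosen point near each $rz$.

\begin{lemma}\label{lem:point}
Assume Hypothesis~\ref{hyp:bd}, and let $z\in\C_+$. There are points $k_r=rz+O(1)$ such that
\[
\log|D(k_r)|\ge r^nU(z)+o(r^n),\qquad r\to\infty.
\]
\end{lemma}

\begin{proof}
The function $h$ has constant sign. After changing the signs of $h$, $H$, and $E$ in \eqref{eq:EH} if necessary, we may assume $h>0$. Let $t_0>0$ be the zero of $\re\Psi(\cdot,z)$, and put
\[
\omega_0=\omega(t_0,z),\qquad\gamma=\Big(\frac{z}{t_0+\omega_0}\Big)^2.
\]
Then $0<|\gamma|<1$ by \eqref{eq:dPsi}. Fix $b\in\C$ such that $b\gamma^j\notin(-\infty,0]$ for all $j\in\Z$; this excludes only countably many rays.

Let $k=rz+O(1)$. By \eqref{eq:debye} and \eqref{eq:dPsi}, the numbers \eqref{eq:e} satisfy, uniformly in $l$,
\be\label{eq:e1}
\log|e_l(k)|=2\re\Psi(\nu,k)+O(\log(r+l)),\qquad
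\frac{e_{l+1}(k)}{e_l(k)}=\Big(\frac{k}{\nu+\omega}\Big)^2(1+o(1)).
\ee
Hence there is $\vartheta<1$ such that for large $r$
\be\label{eq:e2}
|e_l(k)|\ge\E^{cr}\quad\text{if } l\le t_0r/2,\qquad |e_{l+1}(k)|\le\vartheta|e_l(k)|\quad\text{if } l\ge t_0r/2.
\ee
Let $L=L(r)$ be the largest $l$ with $|e_l(rz)|\ge1$. Then $L/r\to t_0$ and $1\le|e_L(rz)|\le C$. For bounded $\zeta$, formulas \eqref{eq:debye} and \eqref{eq:dPsi} also give
\[
e_L(rz+\zeta)=e_L(rz)\,\E^{2\zeta\omega_0/z}(1+o(1)).
\]
Since $\omega_0\ne0$, we can choose $k_r=rz+O(1)$ such that $e_L(k_r)\to b$. By \eqref{eq:e1},
\be\label{eq:e3}
e_{L+j}(k_r)\to b\gamma^j\qquad\text{for every fixed } j\in\Z.
\ee

From now on everything is evaluated at $k_r$. Let $G$ be the diagonal operator with entries $1/e_l$ for $l\le L$ and $1$ for $l>L$. Let $E_L$ and $G_L$ be the operators of Lemma~\ref{lem:av}. By \eqref{eq:e2} and \eqref{eq:e3}, we have $\|G-G_L\|\to0$ and $\|GE-G_LE_L\|\to0$. Together with Lemma~\ref{lem:H}, this shows that
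\[
P=G(I+EH)
\]
differs from $G_L(I+E_Lh)$ by $o(1)$ in norm. Thus $\|P^{-1}\|\le C$ for large $r$, by Lemma~\ref{lem:av}. Moreover,
\[
\|P-I\|_1\le\|G-I\|_1+C\|GE\|_1=O(r^{n-1})
\]
by \eqref{eq:dl} and \eqref{eq:e2}, and so
\[
-\log|\det P|\le\|P^{-1}-I\|_1=O(r^{n-1}).
\]
Since $\det P=D(k_r)\det G$, we arrive at
\[
\log|D(k_r)|\ge\sum_{l\le L}d_l\log|e_l(k_r)|-O(r^{n-1})=r^nU(z)+o(r^n),
\]
where the last step uses \eqref{eq:dl}, \eqref{eq:e1}, and $L/r\to t_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} under Hypothesis~\ref{hyp:bd}]
By Lemma~\ref{lem:glue}, it is enough to identify each subharmonic limit $u$ of a sequence $u_{r_j}$. Lemma~\ref{lem:D} gives $u\le U$ a.e.\ in $\C_+$. On the other hand, \eqref{eq:hartogs} with $z_j=k_{r_j}/r_j$ and Lemma~\ref{lem:point} give $u(z)\ge U(z)$ for all $z\in\C_+$. This proves \eqref{eq:goal}.
\end{proof}

\begin{remark}
Theorem~\ref{th:main} applies to every nonzero radial $V\in C_c^\infty(\R^n)$. It also shows that the resonances of a radial potential determine the radius of its support, and that the absence of resonances found in \cite{ch06} cannot occur for nonzero complex radial potentials.
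\end{remark}

\subsection{Even potentials of one sign}

For a lower bound of the right order, it is enough that a single factor of $D$ is large on the imaginary axis. There the eigenvalues of $S-I$ are real if $V$ has one sign, a fact which underlies \cite{lp} and \cite{va}. Both signs occur, so cancellation in the determinant is possible. If $V$ is even, however, the two signs are separated by parity.

\begin{theorem}\label{th:low}
Let $n\ge3$ be odd. Let $V\ne0$ satisfy \eqref{eq:V}, let $V(-x\xi)=V(x\xi)$, and suppose that $V\ge0$ or $V\le0$. Then
\[
\liminf_{r\to\infty}r^{-n}N(r)>0.
\]
\end{theorem}

\begin{proof}
Let $\varsigma\in\{\pm1\}$ be the sign of $V$, and let $k=\I\sigma$ with $\sigma>0$ large. Then $R_0(\I\sigma)$ is self-adjoint and small, so that
\be\label{eq:Tpos}
\varsigma T(\I\sigma)=|V|^{1/2}\big(I+\varsigma|V|^{1/2}R_0(\I\sigma)|V|^{1/2}\big)^{-1}|V|^{1/2}\ge\tfrac12|V|.
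\ee
We have $\cJ(\I\sigma)=\cI\diag(\E^{\I\pi\nu/2})$, where $\cI$ is defined like $\cJ$ with the modified Bessel function $I_\nu(\sigma x)$ in place of $J_\nu(kx)$. Note that $\cI^\top=\cI^*$ and
\[
-\I\E^{\I\pi\nu}=(-1)^{l+(n+1)/2}.
\]
Let $\mathfrak H$ be the sum of the spaces $\ran\Pi_l$ for which this sign equals $\varsigma$. It consists of all even or of all odd functions on $\Sp$, and it reduces $S(k)$ because $V$ is even. The determinant $D_*(k)$ of the restriction of $S(k)$ to $\mathfrak H$ is an analytic factor of $D(k)$, and
\be\label{eq:Dstar}
D_*(\I\sigma)=\det\nolimits_{\mathfrak H}\big(I+\pi\varsigma\,\cI^*T(\I\sigma)\cI\big).
\ee
By \eqref{eq:Tpos}, all eigenvalues of the operator on the right are at least one. We show that many of them are exponentially large.

There are $\delta>0$ and a set $\Sigma\subset[\delta,1]$ of positive measure such that the set $F_x=\{\xi:|V(x\xi)|\ge\delta\}$ has measure at least $\delta$ for all $x\in\Sigma$. An element $Y\in\mathfrak H$ of degree at most $L$ is the restriction of a homogeneous polynomial of degree at most $L$. By the Remez inequality of \cite{bg}, the supremum of such a polynomial over $\B$ is at most $(4n|\B|/|F|)^L$ times its supremum over any measurable $F\subset\B$. We take for $F$ the cone over the part of $F_x$ on which $|Y|^2$ is at most twice its mean over $F_x$. This part has measure at least $\delta/2$, and we get
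\be\label{eq:remez}
\|Y\|_{L^2(\Sp)}\le C^{L+1}\|Y\|_{L^2(F_x)},\qquad x\in\Sigma,
\ee
with $C$ depending only on $n$ and $\delta$.

If $\eps>0$ is small, then \eqref{eq:debye} gives $I_\nu(\sigma x)\ge\E^{\delta\sigma/2}$ for $x\in[\delta,1]$, $l\le\eps\sigma$, and large $\sigma$. Let $Y\in\mathfrak H$ have degree at most $\eps\sigma$. Applying \eqref{eq:remez} to $(\cI Y)(x\,\cdot)$ and integrating over $x\in\Sigma$, we find
\[
\int_\B|V|\,|\cI Y|^2\ge c\,C^{-2\eps\sigma}\E^{\delta\sigma}\|Y\|^2\ge\E^{\delta\sigma/2}\|Y\|^2,
\]
provided that $\eps$ is small enough and $\sigma$ is large. These $Y$ form a space of dimension at least $c\sigma^{n-1}$. By \eqref{eq:Tpos}, \eqref{eq:Dstar}, and the min-max principle,
\be\label{eq:big}
\log D_*(\I\sigma)\ge c\sigma^n\qquad\text{for all large }\sigma.
\ee

Suppose now that $N(2r_j)=o(r_j^n)$ for some sequence $r_j\to\infty$. By Lemma~\ref{lem:D}, we can apply Lemma~\ref{lem:glue} to $g_j(z)=D_*(r_jz)$ and $N_j=r_j^n$ on the annulus $\frac12<|z|<2$. The limit $u$ satisfies $\Delta u=0$ and vanishes in the lower half of the annulus. Hence $u=0$. But $u(\I)>0$ by \eqref{eq:hartogs} and \eqref{eq:big}, which is a contradiction.
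\end{proof}

\appendix

\section{Subharmonic functions}
\label{app:sub}

We use the following compactness theorem \cite[Theorem~4.1.9]{hor}. Let $u_j$ be subharmonic functions on a domain which are locally uniformly bounded from above. Then either $u_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_\loc$ to a subharmonic function $u$. If $u_j\to u$ in $L^1_\loc$, the sub-mean value property gives
\be\label{eq:hartogs}
\limsup_{j\to\infty}u_j(z_j)\le u(z)\qquad\text{whenever } z_j\to z.
\ee

A positive proportion of the resonances lies close to the real axis. The next lemma allows us to count these as well, although our asymptotic information is confined to $\C_+$.

\begin{lemma}\label{lem:glue}
Let $\cA=\{R^{-1}<|z|<R\}$, $\cA_+=\cA\cap\C_+$, and $\cA_0=\overline{\cA}\cap\R$. Let $N_j\to\infty$, and let $g_j$ be analytic in a neighborhood of $\overline{\cA_+}$. Suppose that $\log|g_j|\le CN_j$ on $\cA_+$, and that $g_j=\E^{\ell_j}$ on $\cA_0$ with continuous $\ell_j$ satisfying $\sup|\ell_j|=o(N_j)$. Put $u_j=N_j^{-1}\log|g_j|$ on $\cA_+$ and $u_j=0$ on $\cA\setminus\cA_+$.

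Then a subsequence of $u_j$ converges in $L^1_\loc(\cA)$ to a function $u$ which is subharmonic in $\cA$. Along this subsequence,
\[
\frac{1}{N_j}\sum_{z\in\cA_+,\ g_j(z)=0}\delta_z\to\frac{1}{2\pi}\Delta u\qquad\text{vaguely on }\cA,
\]
where zeros are counted with multiplicities.
\end{lemma}

\begin{proof}
Consider the Cauchy integrals
\[
\Phi_j(z)=\frac{1}{2\pi\I}\int_{\cA_0}\frac{\ell_j(t)}{t-z}\,dt.
\]
They satisfy $\|\Phi_j\|_{L^1(\cA)}=o(N_j)$. Let $f_j=g_j\E^{-\Phi_j}$ in $\cA_+$ and $f_j=\E^{-\Phi_j}$ in the lower half of $\cA$. Since $\ell_j$ is smooth, the Plemelj formulas show that $f_j$ extends analytically to $\cA$. Its zeros are those of $g_j$ in $\cA_+$.

The subharmonic functions $N_j^{-1}\log|f_j|$ differ from $u_j$ by $o(1)$ in $L^1(\cA)$. Their positive parts are therefore bounded in $L^1(\cA)$, so they are locally uniformly bounded from above. They tend to zero in $L^1$ on the lower half of $\cA$, so they do not tend to $-\infty$. The compactness theorem yields a convergent subsequence. The statement on the zeros follows by applying $\frac{1}{2\pi}\Delta$.
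\end{proof}

\section{Bounded analytic functions in a half plane}
\label{app:bdd}

The next result is a variant of the Ahlfors--Heins theorem for arithmetic progressions.

\begin{lemma}\label{lem:dens}
Let $F$ be bounded and analytic for $\re\nu>\nu_0$. Suppose that $\E^{\eps\nu}F(\nu)$ is unbounded there for every $\eps>0$. Then for each $\beta\in\R$ there is a set $\cL\subset\N$ of density one such that $\log|F(l+\beta)|=o(l)$ as $l\to\infty$ in $\cL$.
\end{lemma}

\begin{proof}
We may assume that $\nu_0=0$ and $|F|\le1$. Let $\zeta_j$ be the zeros of $F$. The canonical factorization (see, e.g., \cite[Chapter~II]{ga}) gives, for $x>0$,
\[
-\log|F(x)|=\eps x+\frac{x}{\pi}\int_\R\frac{d\mu(y)}{x^2+y^2}+\sum_jb_j(x),\qquad
b_j(x)=\frac12\log\Big(1+\frac{4x\re\zeta_j}{|x-\zeta_j|^2}\Big).
\]
Here $\mu\ge0$, $\int(1+y^2)^{-1}d\mu<\infty$, $\sum_j\re\zeta_j/(1+|\zeta_j|^2)<\infty$, and $\eps\ge0$ is such that $|\E^{\eps\nu}F(\nu)|\le1$. Thus $\eps=0$ by assumption. The second term is $o(x)$, and
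\[
\eta(R)=\sum_j\frac{\re\zeta_j}{R^2+|\zeta_j|^2}\to0,\qquad R\to\infty,
\]
both by dominated convergence.

For $R>1$, call $\zeta_j$ near if $|\zeta_j-\frac32R|<R$. There are at most $CR\eta(R)$ near zeros. Let $X_R$ be the set of points of $(\beta+\Z)\cap[R,2R]$ whose distance to all zeros is at least $\frac12$. Only $O(R\eta(R))$ points of $(\beta+\Z)\cap[R,2R]$ are missing from $X_R$. For a near zero,
\[
\sum_{x\in X_R}b_j(x)\le\sum_{x\in X_R}\frac12\log\Big(1+\frac{20R^2}{|x-\zeta_j|^2}\Big)\le CR.
\]
For any other zero and $x\in[R,2R]$ we have $|x-\zeta_j|\ge c(R+|\zeta_j|)$, and so $b_j(x)\le CR\re\zeta_j/(R^2+|\zeta_j|^2)$. Altogether,
\[
\sum_{x\in X_R}\sum_jb_j(x)\le CR^2\eta(R).
\]
Hence $\sum_jb_j(x)\le R\sqrt{\eta(R)}$ for all but $O(R\sqrt{\eta(R)})$ points of $(\beta+\Z)\cap[R,2R]$. It remains to let $R$ run through the powers of two.
\end{proof}

\section{Averaging on the sphere}
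\label{app:av}

Here we prove the invertibility statement used in Lemma~\ref{lem:point}. We replace $\log h$ by its block diagonal part, as in Weinstein's averaging method \cite{we}. The role of the Laplacian is taken by the operator $\diag(\gamma^l)$.

\begin{lemma}\label{lem:av}
Let $h\in C(\Sp)$ be positive. Let $b,\gamma\in\C$ satisfy $0<|\gamma|<1$ and $b\gamma^j\notin(-\infty,0]$ for all $j\in\Z$. For $L\in\N$ put
\[
E_L=\diag(b\gamma^{l-L}),\qquad G_L=\sum_{l\le L}b^{-1}\gamma^{L-l}\Pi_l+\sum_{l>L}\Pi_l.
\]
Then $G_L(I+E_Lh)$ is invertible for large $L$, and the norms of the inverses are bounded.
\end{lemma}

\begin{proof}
Note that $G_L$ and $G_LE_L$ are uniformly bounded. Choose $0<\lam_1<\min h$ and $\lam_2>\max h$. For $\lam\in[\lam_1,\lam_2]$, the diagonal entries of $G_L(I+\lam E_L)$ depend only on $\lam$ and $j=l-L$. They are nonzero by the assumption on $b$, and they tend to $1$ as $j\to+\infty$ and to $\lam$ as $j\to-\infty$. So their moduli are bounded from below by some $\delta>0$.

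Take a real polynomial $f$ on $\Sp$, of degree $d$ say, such that
\[
\lam_1\le\E^f\le\lam_2,\qquad \lam_2\,\|h\E^{-f}-1\|_\infty\,\sup_L\|G_LE_L\|\le\frac{\delta}{2}.
\]
As a multiplication operator,
\[
f=\sum_{|j|\le d}f_j,\qquad f_j=\sum_l\Pi_{l+j}f\,\Pi_l,
\]
where $\Pi_l=0$ for $l<0$. The operator $\E^{f_0}$ is self-adjoint, commutes with all $\Pi_l$, and has its spectrum in $[\lam_1,\lam_2]$. Hence the inverse of $G_L(I+E_L\E^{f_0})$ has norm at most $1/\delta$. For $H_0=\E^{f_0}h\E^{-f}$, a Neumann series now gives
\be\label{eq:H0}
\big\|\big(G_L(I+E_LH_0)\big)^{-1}\big\|\le2/\delta.
\ee

Next, put
\[
\Theta=\sum_{j\ne0}\frac{f_j}{1-\gamma^{-j}},\qquad \Theta'=\sum_{j\ne0}\frac{\gamma^{-j}f_j}{1-\gamma^{-j}},\qquad H_1=\E^{\Theta'}h\,\E^{-\Theta}.
\]
These operators do not depend on $L$, and $\Theta-\Theta'=f-f_0$. Since $f_jE_L=\gamma^{-j}E_Lf_j$, we have $\E^\Theta E_L=E_L\E^{\Theta'}$. Therefore
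\be\label{eq:sim}
G_L(I+E_LH_1)=\exp(G_L\Theta G_L^{-1})\;G_L(I+E_Lh)\;\E^{-\Theta}.
\ee
The operators $G_L\Theta G_L^{-1}$ are uniformly bounded, because $\Theta$ has finitely many nonzero block diagonals and the ratios of neighboring entries of $G_L$ are bounded from above and below. So it suffices to invert the left-hand side of \eqref{eq:sim}.

The operator $\Lambda=\diag(l)=(-\Delta_\Sp+\frac{(n-2)^2}{4})^{1/2}-\frac{n-2}{2}$ is pseudodifferential of order one. Its $m$-fold commutator with $f$ equals $\sum_jj^mf_j$ and has order zero. Solving a Vandermonde system, we see that each $f_j$ is a pseudodifferential operator of order zero. Consequently the $f_j$ commute modulo compact operators with each other and, by uniform approximation, with $h$. Modulo compact operators we thus have $H_1\equiv h\E^{f_0-f}\equiv H_0$. Both $H_0$ and $H_1$ are invertible, and hence
\[
H_1=(I+K)H_0,
\]
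where $K$ is compact, independent of $L$, and $I+K$ is invertible.

As $L\to\infty$, we have $G_L\to0$ and $G_LE_L\to I$ strongly, and the same holds for the adjoints. Hence $KG_L\to0$, $KG_LE_L\to K$, and $G_LE_LK\to K$ in norm. It follows that
\[
G_L(I+E_LH_1)=(I+K)\,G_L(I+E_LH_0)+o(1)
\]
in norm. Together with \eqref{eq:H0} and \eqref{eq:sim}, this proves the lemma.
\end{proof}

\end{document}
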